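# Special Lagrangian torus fibration of quintic Calabi–Yau hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a special Lagrangian torus fibration over $S^3$, singular fibers included, on every Fermat type quintic threefold near the large complex limit, and on almost every quintic in an open subset of the moduli space. The Kähler metric is smooth and lies in the hyperplane class. It is built together with the fibration and is not required to be Ricci-flat.

## 1. Introduction and background

This paper constructs a special Lagrangian torus fibration on the whole of a quintic threefold.

Strominger, Yau and Zaslow [SYZ] proposed that mirror Calabi–Yau threefolds carry dual fibrations by special Lagrangian tori. We use the formulation of Gross [Gr] and Joyce [J1], in which the Kähler form need not be Ricci-flat. Given a Kähler form $\omega$ and a holomorphic volume form $\Omega$, a *special Lagrangian cycle* is a compactly supported closed integral current of middle dimension, on whose oriented tangent planes $\omega=\mathrm{Im}\,\Omega=0$ and $\mathrm{Re}\,\Omega>0$.

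Consider the quintics
$$X=\{z_0z_1z_2z_3z_4=tP(z)\}\subset\mathbb P^4 .$$
For $I\subset\{0,\dots,4\}$ let $P_I$ be the restriction of the quintic form $P$ to $\mathbb C^I$. Call $P$ *transverse* if for every nonempty $I$ the polynomial $P_I$ has no critical point in $(\mathbb C^*)^I$. Then $X$ is smooth for small $t\neq0$. The Fermat type family is the case $P=\sum z_i^5$, $t=1/(5\psi)$.

**Theorem 1.1.** *For transverse $P$ there is $t_0(P)>0$, locally uniform in $P$, with the following property. Let $0<|t|<t_0(P)$, and suppose that either*

*(a) $P=\sum z_i^5$, or*

*(b) $(P,t)$ lies outside a certain countable union of real analytic subsets of positive codimension.*

*Then $X$ has a smooth Kähler form $\omega$ in the hyperplane class, a holomorphic volume form $\Omega$, and a continuous surjection $\pi:X\to S^3$ such that:*

*(i) Every fiber is connected and, taken with multiplicity one, is a special Lagrangian cycle. These cycles vary continuously.*

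*(ii) Over a dense open set $B_0\subset S^3$, with a suitable smooth structure, $\pi$ is a smooth bundle of special Lagrangian $3$-tori. The set $\pi^{-1}(B_0)$ has full measure.*

Ruan [R1] produced a Lagrangian torus fibration of the Fermat type quintic by a gradient flow, and described the special Lagrangian fibration that should exist. He later constructed smooth special Lagrangian fibers for a metric which is not Ricci-flat [R2]. For the Ricci-flat metric, Li [L1] fibered a subset of almost full volume in the Fermat case. By [L2] and [BL] this now holds for all polarized maximal degenerations. None of these results on special Lagrangians reaches the singular fibers.

Global fibrations are known on Borcea–Voisin threefolds. Gross and Wilson [GW] used a degenerate metric, and Goldstein [Go1] used a specially chosen Kähler metric on one example. Both rely on the local product structure of those threefolds. For the quintic the problem is recorded as open in [C].

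We now describe the idea. The singular fibers are expected near a trivalent graph [R1]. It has ten *positive* vertices, indexed by pairs $I\subset\{0,\dots,4\}$, ten *negative* vertices, indexed by triples $K$, and a leg for each inclusion $I\subset K$. Near a positive vertex $(X,\Omega)$ has an exact holomorphic $T^2$-symmetry, and near a negative vertex it has an exact circle symmetry. A circle symmetry turns special Lagrangians into pseudoholomorphic curves, whose degenerations can be controlled.

The obstacle is that the symmetries at the two ends of a leg do not agree. The discrepancy is small, but there is no perturbation theory for the singular fibers along a leg. We therefore factor the discrepancy into an infinite product in which each factor commutes with a circle. The factors are inserted into the Kähler potential in infinitely many thin slabs, and they decay so fast that the metric is smooth. Every singular fiber then has an exact circle symmetry, although the circle changes infinitely often along the leg. The factorization is an analytic relative of the formal factorization by slopes of Kontsevich and Soibelman [KS].

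Several ingredients have earlier sources. Torus invariant fibrations are due to Harvey–Lawson [HL], Goldstein [Go2] and Gross [Gr]. Filling a four-manifold by holomorphic tori appears in [Go1] and [CJL]. Gross [Gr, §4] proposed circle reduction for the negative vertex. There the reduction at level zero is singular. Joyce [J2] analyzed this singularity in flat $\mathbb C^3$ by counting zeros. We also count zeros, but our metric is not flat and we need a different argument.

Section 2 constructs the tori away from the graph. Section 3 constructs the local symmetries and the factorization, and Section 4 the metric. Sections 5 and 6 construct the remaining fibers. Section 7 assembles the fibration, and Section 8 compares it with the expected one.

## 2. Special Lagrangian tori near the large complex limit

### 2.1. Conventions

Put $\sigma=|\Omega|_\omega$. We use the following standard facts.

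**(F1)** Special Lagrangian cycles are calibrated by $\mathrm{Re}\,\Omega$ for a conformal metric [HL], [J1]. A sequence with bounded periods in a compact set has a subsequence converging to a special Lagrangian cycle, and the supports converge in the Hausdorff sense. Regular points are dense. Near a regular point of multiplicity one the convergence is smooth and single-sheeted, by Allard's theorem [Si].

**(F2)** The deformations of a compact special Lagrangian submanifold are unobstructed, also when $\omega$ varies by exact forms [Mc], [J1, §2]. A first order deformation $\xi$ corresponds to a *Jacobi form* $\eta=\iota_\xi\omega$, that is, a solution of $d\eta=0=d(\sigma{*}\eta)$. The form $\sigma{*}\eta$ is a constant multiple of $\iota_\xi\mathrm{Im}\,\Omega$.

**(F3)** If a circle preserves $\omega$ and $\Omega$ and has moment map $\mu$, then $d\mu$ restricts to a Jacobi form. So every compact connected special Lagrangian submanifold in the domain of the action lies in a level of $\mu$ and is invariant.

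In case (a) let $G$ be the group of diagonal matrices of determinant one whose entries are fifth roots of unity. In case (b) let $G$ be trivial. All choices below are made $G$-invariant.

Set
$$s=-\log|t|,\qquad \rho_i=\log|z_i|,\qquad u_i=(\max_k\rho_k-\rho_i)/s\in[0,\infty].$$
We fix $0<\delta\ll\gamma\ll1$ depending on $P$, and then take $s$ large. A quantity is *negligible* if it is $O(e^{-cs})$ for some $c>0$. In Sections 2–4 constants are independent of $t$ and locally uniform in $P$.

### 2.2. A reference potential

For $y\in\mathbb C^4$ put
$$Q(y)=\prod_{l=0}^{\lceil s/2\rceil}\prod_{i=1}^4\left(|y_i|^2+e^{-2l}|y|^2\right).$$
Let $Q_j(z)$ be $Q$ evaluated on the coordinates other than $z_j$, and set
$$\Psi=\log\sum_jQ_j,\qquad p_j=Q_je^{-\Psi},\qquad m_i=\partial\Psi/\partial\rho_i .$$
The form $\omega_\Psi=dd^c\Psi$ is Kähler on $\mathbb P^4$. Its class is a multiple of the hyperplane class, and we rescale at the end. If $z_j$ is the smallest coordinate, then $p_j\ge1/5$.

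**Lemma 2.1.** *(a) If $z_0=1$ is the largest coordinate and $j\ne0$, then*
$$\omega_\Psi\ge c\,p_j\sum_{i\ne0,j}\frac{\sqrt{-1}\,dz_i\wedge d\bar z_i}{|z_i|^2+e^{-s}} .$$

*(b) $Q$ increases in each $|y_i|$, and $\partial\log Q/\partial\log|y_i|\ge1$ where $|y_i|\ge e^{-s/2}|y|$.*

*(c) If $f$ is a $\rho$-derivative of $\Psi$ of fixed positive order, then $f$, $df$ and $dd^cf$ are bounded by a power of $s$, with norms taken in $\omega_\Psi$.*

**Proof:** For (a), use $\omega_\Psi\ge\sum p_j\,dd^c\log Q_j$, and for each $i$ keep the factor with $e^{-l}$ comparable to $\max(|z_i|,e^{-s/2})$. For (b), keep the factor with $l=\lceil s/2\rceil$.

For (c), write $e^\Psi=\sum c_n|z^n|^2$ with $c_n\ge0$ and $|n|=O(s)$. The $\rho$-derivatives of $\Psi$ are the cumulants of the vector $2n$ for the probability weights $c_n|z^n|^2e^{-\Psi}$. In particular $\omega_\Psi$ is given by its covariance. By Cauchy–Schwarz, a joint cumulant of order $k+2$ with two entries $a\cdot n$ is at most $Cs^k$ times the variance of $a\cdot n$. This bounds $dd^cf$, and $df$ and $f$ are bounded in the same way. $\Box$

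### 2.3. The generic tori

Let $b\in\mathbb R^5_{\ge0}$ satisfy $\sum b_i=1$ and $\min b_i=0$. Call $b$ *generic* if one of the following holds:

(I) its largest coordinate exceeds all the others by at least $\delta/2$;

(II) only one coordinate is less than $\delta/2$.

Choose $j$ with $b_j$ maximal. The *chart* $U_b$ is the part of $X$ where $z_j$ is not the largest coordinate and
$$|\rho_i-\rho_k+s(b_i-b_k)|<R\qquad(i,k\neq j).$$
Here $R$ is a large constant.

Normalize $|z|=1$. On $U_b$ the quantity $t/\prod_{i\ne j}z_i$ is $O(e^{-sb_j})$. So the equation of $X$ can be solved uniquely for $z_j=O(e^{-sb_j})$ by contraction. The other coordinates identify $U_b$ with a tube in $(\mathbb C^*)^3$. We use logarithmic coordinates $\rho+\sqrt{-1}\theta$ on it.

Charts with different $j$ overlap only in case (II). There $P$ is a monomial up to a negligible relative error. So all transition maps are monomial up to negligible errors. The generic $b$ form a connected set, so the coordinate tori of all charts represent, up to sign, one class $F\in H_3(X,\mathbb Z)$. Normalize $\Omega$ by $\int_F\Omega=(2\pi)^3$. By the residue formula, in every chart
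$$\Omega=\pm(1+\text{negligible})\bigwedge(d\theta_i-\sqrt{-1}\,d\rho_i).$$

In every chart, $\omega_\Psi$ differs from a $T^3$-invariant Kähler form by an error that is negligible in each $C^k$. In case (II) this follows from the formula for $z_j$. In case (I), Lemma 2.1(b) makes $Q_i/Q_j$ negligible for $i\neq j$, so the invariant form is $dd^c\log Q_j$. Derivatives cost only powers of $s$, by Cauchy estimates at radius $1/s$ for these polynomials of degree $O(s)$. The invariant form is bounded below by Lemma 2.1(a), and its derivatives are bounded by powers of $s$.

**Lemma 2.2.** *Let $\omega=\omega_\Psi+dd^cf$ on a chart, with $f$ negligible in $C^5$. Then the middle half of the chart is covered by a smooth foliation by special Lagrangian tori, which are negligible graphs over the coordinate tori. There is a constant $A$ such that every special Lagrangian graph there of $C^{1,\alpha}$-norm at most $s^{-A}$ is one of them.*

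**Proof:** Consider the graphs $\rho=\rho^0+v(\theta)$, with $v$ of mean zero. The restrictions of $\omega$ and $\mathrm{Im}\,\Omega$ to a graph are exact, and are negligible for $v=0$. Up to a negligible error, their linearization is
$$v\mapsto\big(d(Hv\cdot d\theta),\ \mathrm{div}\,v\big),$$
where $H$ is the Hessian of the invariant potential at $\rho^0$. This operator is elliptic with constant coefficients. It maps $C^{1,\alpha}$ isomorphically onto the pairs of exact $C^{0,\alpha}$ forms. Its inverse and the nonlinear terms are bounded by powers of $s$. The contraction principle gives a unique small solution, and both $v$ and $\partial v/\partial\rho^0$ are negligible. $\Box$

By uniqueness these tori agree on overlaps and are $G$-invariant.

Let $E_k\subset X$ be the closed set on which, after ordering the coordinates so that $u_0\le\dots\le u_4$,
$$u_1\le k\delta,\qquad u_2+2u_3\ge1-2k\delta .$$
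These sets are our neighborhoods of the graph. Every point outside $E_1$ lies in the middle of a chart. Indeed, if $u_1>\delta$ then $\sum u_i=1+O(1/s)$, and we are in case (II). Otherwise $b=(0,u_1,u_2,u_3,1-u_1-u_2-u_3)$ satisfies (I).

We call the tori of Lemma 2.2 through points outside $E_1$ the *generic tori*. Along such a torus the ordered values $u_1,u_2,u_3$ vary by $O(1/s)$.

## 3. Local torus actions

### 3.1. Actions around the vertices

For a pair $I$ and a triple $K$ define open subsets of $\mathbb P^4$:
$$A_I=\{u_i<5\delta\ (i\in I),\ u_j>\gamma\ (j\notin I)\},$$
$$A_K=\{u_i<5\gamma\ (i\in K),\ u_j>2/5\ (j\notin K)\}.$$
These twenty sets cover $E_4$. The only overlaps are the sets $A_I\cap A_K$ with $I\subset K$. All estimates below hold on these domains enlarged by a fixed amount in $\rho$. This margin is used for flows and Cauchy estimates.

A map $z_i\mapsto z_ie^{g_i}$, or a vector field $\sum g_iz_i\partial_i$, is called *logarithmic* if the $g_i$ are holomorphic, homogeneous of degree zero, $G$-invariant, and have sum zero. Its *size* is $\max_i\sup|g_i|$. It is *admissible* if it also preserves $P$ and $dz=dz_0\wedge\dots\wedge dz_4$. Admissible maps preserve $X$ and $\Omega$.

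**Lemma 3.1.** *Let $I$ be a pair or a triple. On $A_I$ there is a logarithmic change of coordinates $z'=\Theta_I(z)$ of negligible size such that*
$$P(z)=P_I(z'),\qquad dz=\vartheta\,dz' .$$
*Here $\vartheta-1$ is negligible, and $\vartheta$ depends only on the $z'_i$ with $i\in I$ and on $\prod_{j\notin I}z'_j$.*

**Proof:** By transversality and the Nullstellensatz there are Laurent polynomials $\beta_i$ of degree $-5$ with $\sum_{i\in I}\beta_iz_i\partial_iP_I=1$. Fix $j\notin I$ and put
$$\xi=\sum_{i\in I}\beta_i(z_i\partial_i-z_j\partial_j),\qquad P_\tau=P_I+\tau(P-P_I).$$
Every monomial of $P-P_I$ contains a variable outside $I$. Since $\delta\ll\gamma\ll1$, its product with any $\beta_i$ is negligible on $A_I$. So $\xi P_\tau-1$ is negligible, and
$$-\frac{P-P_I}{\xi P_\tau}\,\xi$$
is a logarithmic field of negligible size. Its flow for $0\le\tau\le1$ carries $P_I$ to $P$.

In the resulting coordinates, $dz=\vartheta_1dz'$ with $\vartheta_1-1$ negligible. Consider the compact torus that multiplies the $z'_j$, $j\notin I$, by numbers of product one. Let $v_a$ be its holomorphic generators, and let $\vartheta$ be the average of $\vartheta_1$. Integration along its circles gives $\vartheta_1-\vartheta=\sum v_a(k_a)$ with negligible holomorphic $k_a$. The Moser field
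$$-\frac{\sum k_av_a}{\vartheta+\tau(\vartheta_1-\vartheta)}$$
carries $\vartheta\,dz'$ to $\vartheta_1dz'$ and preserves $P_I$. $\Box$

In the coordinates $z'$, the torus in this proof acts by admissible maps. We denote it by $T_I$. It has rank two for a pair. For a triple $K$ it is a circle $T_K$. The potential $\varphi_I=\Psi\circ\Theta_I$ is $T_I$-invariant and defines a Kähler form.

### 3.2. Passing along a leg

Take $I=\{0,1\}$, $K=\{0,1,2\}$ and $A=A_I\cap A_K$, and use the coordinates $\Theta_I$. The field $v=z_3\partial_3-z_4\partial_4$ generates a circle in $T_I$. The generator of $T_K$ is $v+e$, where $e$ is admissible and negligible.

**Proposition 3.2.** *There are admissible fields $\xi_1,\xi_2,\dots$ on $A$ with the following properties.*

*(a) Each $\xi_n$ is a weight vector for $T_I$, and its weight is nonzero on $v$.*

*(b) $\sum_nn^k\,\mathrm{size}(\xi_n)$ is finite and negligible for every $k$.*

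*(c) The maps $\Phi_n=\exp\xi_1\circ\dots\circ\exp\xi_n$ converge to an admissible map $\Phi_\infty$ with $\Phi_\infty^*(v+e)=v$.*

**Proof:** We use a Newton iteration. Let $\varepsilon=e^{-cs}$ bound the size of $e$, and put $\varepsilon_k=\varepsilon^{(3/2)^k}$ and $d_k=2^{-k}$. At stage $k$ we have a circle action with admissible generator $v+e$, where $\mathrm{size}(e)\le\varepsilon_k$. During this stage the domain shrinks by $d_k$ in $\rho$.

The orbits of $v+e$ close up at time $2\pi$. Hence the integrals of the coefficients of $e$ along them vanish. These orbits are within $O(\varepsilon_k)$ of the orbits of $v$, in logarithmic coordinates. So the average of $e$ under $v$ has size $O(\varepsilon_k^2/d_k)$.

Expand $e=\sum e_m$ in weights of $T_I$. Each $e_m$ is admissible. On the smaller domain it has size at most $\varepsilon_ke^{-cd_k|m|}$, by the complexified action. Put $N_k=Cd_k^{-1}|\log\varepsilon_k|$. The terms with $|m|>N_k$ have total size at most $\varepsilon_k^2$.

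For each of the $O(N_k^2)$ weights with $|m|\le N_k$ and $m(v)\ne0$, take $\xi=\pm e_m/m(v)$, with the sign chosen so that $[\xi,v]=-e_m$. Pull $v+e$ back by the composition of their time-one flows, in any order. The first order terms cancel these $e_m$. The new error has size at most
$$CN_k^4d_k^{-2}\varepsilon_k^2\le\varepsilon_{k+1}.$$

List the fields of all stages in order. The first $k$ stages use at most $C^{k+1}s^2$ fields, and those of stage $k$ have size at most $\varepsilon_k$. This gives (b) and (c). $\Box$

Put $T_n=\Phi_nT_I\Phi_n^{-1}$ for $0\le n\le\infty$, with $\Phi_0=\mathrm{id}$. Then $T_0=T_I$ and $T_\infty\supset T_K$. The identity component of the kernel of the weight of $\xi_n$ commutes with $\exp\xi_n$. Therefore **$T_{n-1}$ and $T_n$ have a circle $S_n$ in common.** By (a), $S_n$ acts with nonzero weight on $z_2$, in the coordinates in which $T_n$ is linear.

### 3.3. The fiber class does not split

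In the coordinates $\Theta_K$ put $z_0=1$, $x=z_3$, $y=z_4$. Let $M_K$ be the part of $X$ on which these coordinates lie in $A_K$. It is given by
$$xy=w(z_1,z_2),\qquad w=\frac{tP_K}{z_1z_2},\tag{3.1}$$
over a tube $\hat Y\subset(\mathbb C^*)^2$ with convex base. The variables $x,y$ range in discs of radius greater than $|w|^{1/2}$. The curve $D=\{w=0\}\subset\hat Y$ is smooth.

**Lemma 3.3.** *No $G$-invariant class in $H_3(M_K,\mathbb Z)$ has period in the real interval $(0,(2\pi)^3)$. In particular, a special Lagrangian cycle in $M_K$ of period $(2\pi)^3$ is not a sum of two nonzero $G$-invariant special Lagrangian cycles.*

**Proof:** *Case (a).* The manifold $M_K$ retracts onto $\{|x|=|y|\}$. This is $\hat Y\times S^1$ with the circles over $D$ collapsed. So $H_3(M_K)\cong H_2(\hat Y,D)$, equivariantly, and $F$ corresponds to the coordinate torus of $\hat Y$.

The group $G$ acts on $\hat Y$ through a free action of $\mathbb Z_5^2$. The quotient of $D$ is a pair of pants in the line $1+Z_1+Z_2=0$, where $Z_i=z_i^5$. So the quotient pair is homotopy equivalent to $(T^2,S^1\vee S^1)$, which has a single relative cell. Thus $H_2(\hat Y,D)=\mathbb Z[\mathbb Z_5^2]$, and its invariant elements are the multiples of $F$.

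*Case (b).* The class $F$ is primitive in $H_3(X,\mathbb Z)$. By deformation it suffices to see this for the Fermat polynomial and $t>0$. There the positive real locus is a compact $3$-manifold which meets a coordinate torus transversally in one point.

For $\alpha\in H_3(X,\mathbb Z)$, the ratio $\int_\alpha\Omega/\int_F\Omega$ is locally holomorphic in $(P,t)$. Suppose it is a constant $\lambda$. The derivatives of $\Omega$ in the family of all quintics span $H^3(X,\mathbb C)$ [Gri]. So $\alpha=\lambda F$ modulo torsion, and $\lambda$ is an integer. The set excluded in Theorem 1.1(b) is by definition the set where some nonconstant ratio is real. $\Box$

## 4. The Kähler metric

We keep the notation of §3.2. To measure position along the leg we use
$$h=\frac12-\frac{2m_2-m_3-m_4}{4s}.$$
Up to constants, this is the moment map of $\nu=2z_2\partial_2-z_3\partial_3-z_4\partial_4$.

On $A$ the weights $p_0,p_1,p_2$ are negligible. Differentiating $Q$ gives
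$$m_2=2s(\tfrac12-u_2)+O(1),$$
$$0\le m_3+m_4\le2s\big(\tfrac12-\min(u_3,u_4)\big)_++O(1).$$
Hence on $E_4\cap A$,
$$u_2-o(1)\le h\le\tfrac54u_2+2\delta+o(1).\tag{4.1}$$
So $h<1.5\gamma$ near the end $u_2=\gamma$ of this set, and $h>4.5\gamma$ near the end $u_2=5\gamma$.

For $0\le n\le\infty$ define
$$\varphi_n=\varphi_I\circ\Phi_n^{-1},\qquad h_n=h\circ\Theta_I\circ\Phi_n^{-1},\qquad b_n=3\gamma+\frac{\gamma}{n+1}.$$
The functions $\varphi_n$ and $h_n$ are $T_n$-invariant.

For $1\le n<\infty$ choose a cutoff $\chi_n$ on $\mathbb R$ which equals $1$ to the left of the middle third of $[b_n,b_{n-1}]$ and $0$ to its right. Its $k$-th derivative may be taken $O(n^{2k})$. Let $\chi_\infty$ equal $1$ on $(-\infty,2\gamma]$ and $0$ on $[2.2\gamma,\infty)$. On $A$ set
$$\varphi=\varphi_0+\sum_{n=1}^\infty\chi_n(h_n)(\varphi_n-\varphi_{n-1})+\chi_\infty(h_\infty)(\varphi_K-\varphi_\infty).\tag{4.2}$$
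For fixed $t$ the series converges in every $C^k$, by Proposition 3.2(b). By (4.1), $\varphi$ equals $\varphi_I$ near one end of $E_4\cap A$ and $\varphi_K$ near the other. Doing this on all thirty legs defines a smooth potential $\varphi$ on $E_4$.

**Proposition 4.1.** *There is a $G$-invariant Kähler form $\omega=\omega_\Psi+dd^cf$ on $X$ such that $\omega=dd^c\varphi$ on $E_3$, and $f$ is negligible in $C^5$ in all charts.*

**Proof:** We first show that on $X\cap A$, with $z_0=1$ the largest coordinate and norms taken in $\omega_\Psi|_X$,
$$|d\log z_1|,\ |d\log z_2|\le C,\qquad|dz_3|,\ |dz_4|\le Ce^{-2s/5}.\tag{4.3}$$
Suppose $|z_4|\le|z_3|$. Lemma 2.1(a) with $j=4$ gives all the bounds except the one for $dz_4$. If $|z_3|\le e^{-s/2}$, then $Q_3$ and $Q_4$ are comparable, and the same lemma with $j=3$ gives that bound too. Otherwise differentiate $z_4=tP/(z_1z_2z_3)$, and use $|d\log z_3|\le C$ and $|t/(z_1z_2z_3)|\le e^{-s/2+6\gamma s}$.

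For a function $f$ on $X\cap A$, let $\|f\|$ be the supremum of $|f|$, $|df|$, $|dd^cf|$ and of the $C^5$-norms of $f$ in the charts. By (4.3) and the Cauchy estimates, $\|\mathrm{Re}\,g\|\le C\sup|g|$ for $g$ holomorphic on the enlarged domain.

Together with Lemma 2.1(c), this gives $\Theta^*\omega_\Psi\le2\omega_\Psi$ on $X\cap A$ for every negligible logarithmic map $\Theta$. So $\|m_i\circ\Theta\|$ is bounded by a power of $s$. Let $\Theta_0,\Theta_1$ be two such maps, with exponents $g^0,g^1$, and interpolate the exponents linearly. Then
$$\Psi\circ\Theta_1-\Psi\circ\Theta_0=\int_0^1\sum_i(m_i\circ\Theta_\tau)\,\mathrm{Re}(g_i^1-g_i^0)\,d\tau .\tag{4.4}$$
It follows that the $n$-th term of the series in (4.2) has norm at most $s^Cn^C\,\mathrm{size}(\xi_n)$. The last term of (4.2) and the difference $\varphi_0-\Psi$ are negligible for the same reason. Thus $\|\varphi-\Psi\|$ is negligible, and $dd^c\varphi$ is positive on $X\cap A$.

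On the rest of $E_4$ the potential $\varphi$ is some $\varphi_I$ or $\varphi_K$. So it is Kähler there, and by (4.4) it is negligibly close to $\Psi$ in the charts. Finally, $E_4\setminus E_3$ is covered by charts. We can therefore cut off $\varphi-\Psi$ there, using a function whose derivatives are bounded in the charts. $\Box$

The same estimate shows that the potential
$$\varphi_{n-1}+\chi_n(h_n)(\varphi_n-\varphi_{n-1})\tag{4.5}$$
defines an $S_n$-invariant Kähler form on all of $X\cap A$.

Define *walls* in $E_3\cap A$ by $H_n=\{h_n=b_n\}$ for $0\le n\le\infty$, and $H_*=\{h_\infty=2.6\gamma\}$. The quantity $(n+1)^3|h_n-h_\infty|$ is negligible uniformly in $n$, while $b_{n-1}-b_n$ is comparable to $n^{-2}$. So the walls are disjoint and occur in order. They divide $E_3$ into closed *zones*:

| Zone | Position | Potential | Symmetry |
|---|---|---|---|
| positive zone | around $I$, up to the walls $H_0$ | $\varphi_I$ | $T_I$ |
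| $n$-th slab | between $H_{n-1}$ and $H_n$ | (4.5) | $S_n$ |
| band | between $H_\infty$ and $H_*$ | $\varphi_\infty$ | $T_\infty$ |
| negative zone | around $K$, up to the walls $H_*$ | $\varphi$ | $T_K$ |

Near $H_n$, for $n<\infty$, we have $\varphi=\varphi_n$. Near $H_*$ we have $\varphi=\varphi_\infty$.

From now on $t$ is fixed, and constants may depend on it.

## 5. Construction of the fibers by reduction

### 5.1. Zones with a two-torus symmetry

Consider $T=T_I$ with the form $dd^c\varphi_I$, or $T=T_n$ with the form $dd^c\varphi_n$. The fibration here is that of [HL], [Go2] and [Gr].

In the linearizing coordinates, with $z_0=1$, the equation of $X$ is
$$z_2z_3z_4=tP_I(1,z_1)/z_1 .$$
Contracting $\Omega$ with the generators of $T$ gives a holomorphic $1$-form in $z_1$. It is negligibly close to a multiple of $d\log z_1$, and it has real period. So its imaginary part is $d\lambda$, where the level sets of $\lambda(z_1)$ are circles. If $\mu_T$ is the moment map, the level sets of $(\mu_T,\lambda)$ are special Lagrangian.

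By strict convexity of the potential along complexified orbits, $(\mu_T,z_1)$ separates the $T$-orbits. It therefore embeds the orbit space as an open subset of $\mathbb R^2\times\mathbb C^*$. So a compact component of a level set is the whole level set, and consists of one orbit over each point of a circle. It is a smooth torus unless it contains a degenerate orbit.

Take a component through a point of $E_2$ which lies in a positive zone, in a band, or near a wall. By (4.1) it cannot leave through the ends of a leg, since $h_n$ is constant on it. If it meets $\partial E_2$, then by (F3) it is the generic torus, for the invariant form, through that point. In either case it is compact. We take these level sets as fibers.

The form $\omega$ agrees with the invariant form along these fibers. So they are special Lagrangian for $\omega$, and by Lemma 2.2 those that leave $E_1$ are generic tori of $\omega$. In particular, **no generic torus crosses a wall.** By (F3), a generic torus meeting $E_2$ is invariant under the symmetry of its zone.

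These fibers have period $(2\pi)^3$ and are $G$-invariant. They vary continuously as cycles, since $(\mu_T,\lambda)$ is a submersion away from the degenerate orbits. On the first homology of a smooth fiber, each element of $G$ acts unipotently and with finite order, hence trivially.

### 5.2. Pseudoholomorphic tori

We reduce by a circle $S$, at a level $\mu=a$ of its moment map, in two situations.

**(S)** The circle is $S_n$, with the potential (4.5), or the circle $\nu$ of $T_\infty$, with the potential $\varphi_\infty$. In the linearizing coordinates let $Y=\{\mu=a,\ \arg z_2=0\}$. By convexity along orbits, the complexified action embeds $Y$ as an open subset of the surface
$$\hat Y=\{z_3z_4=tP_I(1,z_1)/z_1\},$$
where $z_1$ ranges in an annulus. The group $H_2(\hat Y)$ has a basis consisting of a cycle of five $(-2)$-spheres. We denote their sum by $F$.

**(N)** The circle is $T_K$ and $a\ne0$. We normalize $\mu$ as the derivative of $\varphi$ along $(x,y)\mapsto(e^\tau x,e^{-\tau}y)$. It increases strictly along this flow and vanishes where $x=y=0$. Let $Y=\{\mu=a,\ x>0\}$ if $a>0$, and $Y=\{\mu=a,\ y>0\}$ if $a<0$. Then $Y$ embeds as an open subset of the tube $\hat Y$ of (3.1). The group $H_2(\hat Y)$ is generated by the torus class, again denoted by $F$.

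In both situations the intersection form of $\hat Y$ is negative semidefinite, with radical $\mathbb ZF$. The slice $Y$ carries a reduced Kähler form $\omega_a$. Contracting $\Omega$ gives a holomorphic $2$-form $\Omega_Y$, which extends to $\hat Y$. The finite subgroup $\Gamma\subset G\times S$ that preserves the slice acts on $Y$. A $\Gamma$-invariant special Lagrangian $C\subset Y$ lifts to the $G$-invariant special Lagrangian $S\cdot C\subset X$.

After normalization, $\omega_a$, $\mathrm{Re}\,\Omega_Y$ and $\mathrm{Im}\,\Omega_Y$ are an orthonormal frame of self-dual forms. Let $J$ be the orthogonal almost complex structure defined by the second of them. Then the special Lagrangians in $Y$ are exactly the $J$-holomorphic curves. Moreover $J$ is compatible with the symplectic form $\mathrm{Re}\,\Omega_Y$, and $c_1(J)=0$.

We use Gromov compactness, positivity of intersections and the adjunction formula [MS]. We also use that a $J$-holomorphic integral cycle is a $J$-holomorphic curve with multiplicities and isolated singular points [RT].

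Call an embedded $J$-holomorphic torus *good* if it has class $F$, carries a nonzero class of $H_1(\hat Y,\mathbb R)$, and is preserved by $\Gamma$ with trivial action on its homology. The smooth invariant fibers constructed so far reduce to good tori. A *fiber curve* is the image of a Gromov limit of good tori lying in a compact subset of $Y$.

**Lemma 5.1.** *(a) A compact connected $J$-holomorphic curve that meets a fiber curve is contained in it.*

*(b) The fiber curves that are not good tori lie in a countable union of $J$-holomorphic spheres. In situation (N) there are none.*

*(c) Let $N\subset Y$ be compact. Suppose that good tori lying in a fixed compact set cover a dense subset of a neighborhood of $\partial N$. Then every point of $N$ lies on a fiber curve.*

**Proof:** (a) An irreducible component that meets the fiber curve without lying in it has positive intersection with $F$. This is impossible, since $F$ is in the radical.

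(b) Suppose a component of the limit covers a simple curve of genus one. By adjunction that curve has nonnegative square. So it has square zero, is embedded, and its class is a positive multiple of $F$. Comparing areas shows that it is the whole limit, with multiplicity one. The convergence is then smooth, and the limit is a good torus.

Otherwise the limit is a union of simple spheres. This cannot happen in (N), where $\hat Y$ is aspherical. A sphere of negative square is unique in its class, so there are countably many of those.

A sphere of square zero has class $F$ and is the whole limit. Its parametrization is not injective, because every neighborhood of its image carries a nonzero class of $H_1(\hat Y,\mathbb R)$. So two of its local branches intersect. By positivity, every sphere with a nearby parametrization meets it, and so has the same image by (a). Hence these spheres are also countable.

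(c) A nonzero Jacobi form on a surface has isolated zeros of negative index. So on a torus it has no zeros. By (F2), the deformations of a good torus foliate a neighborhood of it. They are good, because $\Gamma$ acts trivially on the tangent space of their moduli space. So the union $U$ of all good tori is open.

A good torus meeting $N$ either lies in $N$ or meets $\partial N$. In the second case it lies in the given compact set, by (a). Thus every point of $\overline U\cap\mathrm{int}\,N$ lies on a fiber curve.

Let $Z$ be the countable union in (b). It has Hausdorff dimension at most two, so it does not disconnect any component $N'$ of $\mathrm{int}\,N$. The set $U$ is open and closed in $N'\setminus Z$, and meets it near $\partial N$. So $U$ is dense in $N'$. $\Box$

### 5.3. The slabs

Apply Lemma 5.1(c) at each level of $S_n$, taking for $N$ the part of $Y$ in $E_2$ and in the $n$-th slab. Its boundary lies in $\partial E_2\cup H_{n-1}\cup H_n$. The hypothesis holds there by Lemma 2.2 and §5.1. We take the lifts of the fiber curves as fibers.

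By Lemma 5.1(a), two of them are equal or disjoint, and they agree with the earlier fibers wherever they meet them. Each is the support of a limit of $G$-invariant tori of period $(2\pi)^3$. By Lemma 3.3 this limit has multiplicity one.

## 6. Geometry of the fibers at a negative vertex

### 6.1. Limit leaves

Let $N$ be the intersection of a negative zone with $E_2$. A neighborhood of $\partial N$ is already covered by a continuous family of $T_K$-invariant fibers. We call these the *known* fibers.

By Lemma 5.1, every point in or near $N$ with $\mu\neq0$ lies on a unique lift of a good torus. Call these lifts *leaves*. A *limit leaf* is a limit of leaves whose levels $a$ tend to zero. A limit leaf is either a known fiber or lies in the interior of $N$. Every point of $N\cap\mu^{-1}(0)$ lies on a limit leaf. This section proves the following.

**Proposition 6.1.** *Two limit leaves that meet are equal.*

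The fixed curve $\Sigma=\{x=y=0\}$ projects isomorphically to $D$. Let $r$ be the distance to $\Sigma$, and let $(w,\zeta)$ be local coordinates on $\hat Y$ near $D$. Near $\Sigma$ the invariant potential is a smooth function of $|x|^2,|y|^2,xy,\zeta$. So $\mu=\alpha|x|^2-\alpha'|y|^2$ with $\alpha,\alpha'$ smooth and positive. On the level $a$ we therefore have
$$r^2\asymp|a|+|w|,\qquad\omega_a\asymp|d\zeta|^2+r^{-2}|dw|^2 .\tag{6.1}$$
Away from $D$, the forms $\omega_a$ converge smoothly to $\omega_0$ as $a\to0$.

**Lemma 6.2.** *A limit leaf $L$ has multiplicity one, and $G$ permutes transitively the irreducible components of its reduced curve in $\hat Y\setminus D$.*

**Proof:** Take the $G$-orbit of one component, with multiplicity one, and lift it to a current $L'$. Its boundary is a compactly supported flat $2$-cycle in the surface $\Sigma\subset M_K$, which has no compact component. By the constancy theorem [Fe, 4.1.31], $\partial L'=0$. So $L'$ and $L-L'$ are $G$-invariant special Lagrangian cycles. Lemma 3.3 gives $L=L'$. $\Box$

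**Lemma 6.3.** *Every limit leaf is a limit of leaves along any prescribed sequence of nonzero levels tending to zero.*

**Proof:** This is clear for known fibers. So let $L\subset\mathrm{int}\,N$.

Consider a path of Kähler forms $\omega^\tau$ on the reduced space, with $\partial_\tau\omega^\tau=d\beta$. By (F2), a special Lagrangian torus $C$ can be moved along the path with a velocity $\xi$ for which $\iota_\xi\mathrm{Im}\,\Omega_Y$ is exact. For $\eta=\iota_\xi\omega^\tau$, the form $\eta+\beta$ is closed and $\sigma{*}\eta$ is exact. Hence
$$\int_C\sigma|\eta|^2\le\int_C\sigma|\beta|^2\le C\sup|\beta|^2 .$$
So the integral over $C$ of a fixed test form supported off $D$ changes by at most $C\int\sup|\beta|\,d\tau$. By the proof of Lemma 5.1(b), the motion continues as long as the torus stays in a compact set.

For $a>0$, the forms $\omega_a$ and $\omega_{-a}$ have the potentials
$$\phi_a=(\varphi-a\log|x|)\big|_{\mu=a},\qquad\phi_{-a}=(\varphi-a\log|y|)\big|_{\mu=-a}.$$
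These are critical values along the conics (3.1). We use two kinds of path.

The first runs through the forms $\omega_b$, with $b$ going from $a$ towards $0$. We have $\partial_b\phi_b=-\log|x|$ and $|x|^2\ge cb$. So $\int\sup|\beta|\le C\sqrt a$. The same holds for negative levels.

The second is the straight segment between $\omega_a$ and $\omega_{-a}$. Let $\phi$ be a smooth extension of $\varphi|_\Sigma$ to $\hat Y$. By invariance, $|d(\varphi-\phi)|\le Cr$ on $X$. Using horizontal lifts and (6.1), we get
$$|d(\phi_a-\phi_{-a})|\le C(a+|w|)^{1/2}$$
for every metric on the segment. Also $\phi_a-\phi_{-a}\to0$ smoothly off $D$. So $\sup|\beta|\to0$ as $a\to0$.

Start from leaves converging to $L$ and follow these paths. The resulting curves still converge, off $D$, to the reduction of $L$. It remains to see that they do not reach the image of $\partial N\cap\mu^{-1}(0)$.

For every form on our paths, that set is covered by holomorphic tori of class $F$ close to the reduced known fibers. The generic tori avoid $\Sigma$, so they persist by (F2). Near $H_*$ all the forms are invariant under $T_\infty/T_K$, and we take the common level sets of its moment map and $\lambda$. A moving torus that reached this set would equal one of these tori, by positivity of intersections. In the limit $L$ would be contained in a known fiber meeting $\partial N$. By Lemma 6.2 it would equal that fiber, a contradiction.

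So we can reach every level closer to zero, of either sign. The tori obtained are leaves by Lemma 5.1(a). $\Box$

**Corollary 6.4.** *Two limit leaves that meet outside $\Sigma$ are equal.*

**Proof:** If their reduced curves share a component, use Lemma 6.2. Otherwise they have an isolated intersection of positive index. This intersection persists for approximating leaves, which by Lemma 6.3 can be taken in the same levels. These leaves are then equal. $\Box$

### 6.2. An estimate for Jacobi forms

It remains to prevent limit leaves from colliding on $\Sigma$. For this we bound from below the rate at which neighboring leaves separate.

Let $L$ be a leaf, $C$ its reduced torus, and $\mathcal J$ the plane of Jacobi forms on $C$. Give $\mathcal J$ an arbitrary norm. Nonzero Jacobi forms have no zeros, so evaluation at $q\in C$ has an inverse
$$\Lambda_q:T_q^*C\to\mathcal J .$$
Constants in this subsection do not depend on the leaf or on the norm.

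Let $\mathcal D=\sigma^{-1}\mathrm{div}(\sigma\nabla\,\cdot\,)$ on $L$. If $g$ is invariant and $\mathcal Dg=0$, then $dg$ satisfies the Jacobi equations on $C$. Let $\mathrm{pr}$ be the nearest point projection to $\Sigma$. Fix finitely many real functions on $\Sigma$ whose differentials span $T^*\Sigma$, and let $\zeta_i$ be their pull-backs by $\mathrm{pr}$.

**Lemma 6.5.** *Let $\xi$ satisfy the Jacobi equations near a proper compact subset $U\subset C$. Then $|\Lambda\xi|$ attains its maximum over $U$ on $\partial U$.*

**Proof:** Let $\eta\in\mathcal J$ have norm greater than $\max_{\partial U}|\Lambda\xi|$. For $0\le\tau\le1$, the form $\eta-\tau\xi$ has no zero on $\partial U$. Its total index in $U$ is zero for $\tau=0$, hence also for $\tau=1$. All its zeros have negative index, so there are none. Thus $\Lambda\xi$ does not take the value $\eta$ in $U$. $\Box$

We have no curvature bound for the leaves, so we work in conformal parametrizations.

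**Lemma 6.6.** *For $q\in C$ put $r_q=r(q)$. There is a conformal embedding $u$ of the unit disc $\Delta$ into $C$, with $u(0)=q$ and image within distance $r_q/10$ of $q$, with the following properties.*

*(a) After the target is rescaled by $1/r_q$, every sequence of such maps has a subsequence converging smoothly to a nonconstant pseudoholomorphic disc.*

*(b) Let $r_q^2\mathfrak d$ be the largest absolute Jacobian of a pair among the functions $r\circ u$, $\zeta_i\circ u$. If $r_q$ is small, then $\int_\Delta\log\mathfrak d\ge-C$.*

**Proof:** (a) The rescaled reduced spaces have bounded geometry near $q$. The rescaled curves have locally bounded area, by the monotonicity formula in $X$. Take a small coordinate ball $\mathcal B$ of definite radius, centered at $q$, with boundary transverse to $C$. Choose its coordinates $Z$ so that $J$ and $\mathrm{Re}\,\Omega_Y$ are standard at the center. A small exact perturbation $\omega'$ of $\mathrm{Re}\,\Omega_Y$ tames $J$ and equals $dd^c_J|Z|^2$ on $\mathcal B$.

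The component of $C\cap\mathcal B$ through $q$ is a disc. Indeed, $\pi_1(C)$ injects into $\pi_1(\hat Y)$. So otherwise some boundary circle of this component would bound a disc $\Delta'\subset C$ on its other side. Since $\pi_2(\hat Y)=0$, we would have
$$0<\int_{\Delta'}\omega'=\int_{\partial\Delta'}d^c_J|Z|^2<0 .$$

Let $u$ be the Riemann map of this disc, with $u(0)=q$. There is no bubbling in $\mathcal B$, so these maps have interior bounds in every $C^k$. Green's formula for $|Z\circ u|^2$ gives
$$c\le\int_\Delta\log(1/|z|)\,|du|^2 .$$
The area is bounded, so a thin boundary annulus contributes little to this integral. Hence limits are nonconstant. Now restrict $u$ to the disc of radius $1/2$ and reparametrize.

(b) As $r_q\to0$, the limit is a real analytic curve in a reduction of flat $\mathbb C^3$. There the metric is a product in $(w,\zeta)$, and $r$ is a strictly increasing function of $|w|$.

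Suppose $(r,\zeta)$ had rank at most one along the limit curve. By the Lagrangian condition, both $\zeta$ and $w$ would have rank at most one. So the curve would locally be a product of two plane curves. These are straight because $\mathrm{Im}\,\Omega_Y=0$. But $|w|$ is not constant on a straight segment, which is a contradiction.

So one of the Jacobians converges smoothly to a real analytic function that is not identically zero. Near each point, some directional derivative of fixed order is then uniformly bounded below. The standard sublevel set estimate bounds the integral of the logarithm. $\Box$

**Lemma 6.7.** *For small $r_q$ and any invariant function $g$,*
$$|\Lambda_q|\le C\sup\Big(|\Lambda\,dr|+\sum_i|\Lambda\,d\zeta_i|\Big),\tag{6.2}$$
$$|\Lambda_q\,dg|\le C\sup|\Lambda|\cdot\big(r_q^{-1}\sup|g|+r_q\sup|\mathcal Dg|\big).\tag{6.3}$$
*The suprema are over the points of $C$ within distance $r_q/10$ of $q$.*

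**Proof:** Let $M'$ be the supremum in (6.2), and let $\eta\in\mathcal J$ have norm one. By the similarity principle,
$$u^*\eta=\mathrm{Re}(e^bW\,dz),\qquad|b|\le C,\tag{6.4}$$
where $W$ is holomorphic and nowhere zero. At each point of $\Delta$, express $\eta$ in terms of the pair of differentials with the largest Jacobian, and apply $\Lambda$. Cramer's rule gives
$$1\le\frac{CM'|W|}{r_q\mathfrak d}.$$
Average $\log|W|$ over $\Delta$ and use Lemma 6.6(b). This gives $|W(0)|\ge cr_q/M'$. Hence every covector $\beta$ at $q$ satisfies
$$|\Lambda_q\beta|\le CM'\,|u^*\beta|/r_q .$$
Since $|du|\le Cr_q$, we get (6.2). The interior gradient estimate for $g\circ u$ gives (6.3). $\Box$

**Proposition 6.8.** *There is $r_1>0$ such that, with $m=\sup_{r\ge r_1}|\Lambda|$,*
$$|\Lambda|\le Cm/r\ \text{ on }C,\qquad|\Lambda\,d\zeta_i|\le Cm|\log r|\ \text{ where }r\le r_1 .$$

**Proof:** Put $M=\sup_Cr|\Lambda|$. It is finite because the leaf is smooth and compact. For small $\varrho$ define
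$$\mathfrak t(\varrho)=\sup_{r=\varrho}\max_i|\Lambda\,d\zeta_i|,\qquad\mathfrak r(\varrho)=\sup_{r=\varrho}|\Lambda\,d(r^2/2)|,$$
with the value zero if the set is empty. The functions used below are the Hamiltonians of the translations and of a rotation of flat $\mathbb C^3$. We correct them to solutions of $\mathcal Dg=0$ and apply Lemma 6.5.

The mean curvature of $L$ is bounded. So for an ambient function $g$,
$$\mathcal Dg=\mathrm{tr}_L\,\mathrm{Hess}\,g+O(|\nabla g|).$$
The trace of a Hermitian form on a Lagrangian plane is half its full real trace. In particular $\mathcal D(r^2)=4+O(r)$.

*Translations.* Let $L_\varrho=L\cap\{r\le\varrho'\}$, where $\varrho'\in[3\varrho,4\varrho]$ is a regular value. Solve $\mathcal Dg'=-\mathcal D\zeta_i$ on $L_\varrho$ with zero boundary values. The solution is invariant. The barrier $16\varrho^2-r^2$ gives $|g'|\le C\varrho^2$. By (6.3), $|\Lambda\,dg'|\le CM$ where $\varrho\le r\le2\varrho$. Apply Lemma 6.5 to $d(\zeta_i+g')$ on $\{r\le2\varrho\}$. We obtain $\mathfrak t(\varrho)\le\mathfrak t(2\varrho)+CM$, and hence
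$$\mathfrak t(\varrho)\le Cm+CM|\log\varrho|\qquad(\varrho\le2r_1).\tag{6.5}$$

*Rotation.* Fix $q$ with $r(q)=\varrho$, and put $p=\mathrm{pr}(q)$. Take a smooth function on $\Sigma$ which is the squared distance from $p$ near $p$ and is bounded below elsewhere, uniformly in $p$. Let $k$ be its pull-back by $\mathrm{pr}$. For a small exponent $\epsilon>0$ put
$$\mathsf d=(k+\varrho^2)^{1/2},\quad\ell=\varrho^{\epsilon/2},\quad\chi=\frac{\ell}{\ell+\mathsf d^{\epsilon}},\quad g=\chi\cdot\Big(k-\frac{r^2}2\Big).$$
The constants $C$ below do not depend on $\epsilon$.

On $L_\varrho$ we have $\mathcal Dk=2+O(\mathsf d)$, and so $\mathcal D(k-r^2/2)=O(\mathsf d)$. Also
$$|\nabla^j\chi|\le C\epsilon\chi(1-\chi)\mathsf d^{-j}\quad(j=1,2),\qquad\chi\mathsf d\le C\ell .$$
Therefore
$$|\mathcal Dg|\le CV,\qquad V=\epsilon(1-\chi)+\ell .$$
The weight $V$ satisfies $|\nabla^jV|\le C\epsilon V\varrho^{-j}$. So for small $\epsilon$ and $\varrho$,
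$$\mathcal D\big((16\varrho^2-r^2)V\big)\le-2V .$$
Hence the solution of $\mathcal Dg'=-\mathcal Dg$ with zero boundary values satisfies $|g'|\le C\varrho^2V$. By (6.3), $|\Lambda\,dg'|\le CMV$ where $\varrho\le r\le2\varrho$.

The form $dg+\chi\,d(r^2/2)$ is a combination of the $d\zeta_i$ with coefficients $O(\ell)$. So on $\{r=2\varrho\}$,
$$|\Lambda\,d(g+g')|\le\chi\,\mathfrak r(2\varrho)+(1-\chi)\,C\epsilon M+C\ell\,(\mathfrak t(2\varrho)+M).$$
At $q$ we have $dg=-\chi\,d(r^2/2)$ and $1-\chi\le\ell$. Lemma 6.5 now gives
$$\mathfrak r(\varrho)\le\max\{\mathfrak r(2\varrho),\,C\epsilon M\}+C\varrho^{\epsilon/2}(\mathfrak t(2\varrho)+M).\tag{6.6}$$

*Conclusion.* Iterate (6.6) up to the radius $r_1$, using (6.5). Then apply (6.2). The result is
$$M\le Cm+C\epsilon M+C(m+M)\sum_{\varrho=2^{-j}r_1,\ j\ge0}\varrho^{\epsilon/2}|\log\varrho| .$$
Choose $\epsilon$ so that $C\epsilon\le1/4$. Then choose $r_1$ so that $C$ times the sum is at most $1/4$. We get $M\le Cm$, and (6.5) finishes the proof. $\Box$

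### 6.3. Limit leaves do not collide

Fix a limit leaf $L_0$. Take a regular point $q_0\notin D$ of its reduced curve, and a small disc $\Delta_0\subset\hat Y$ transverse to the curve at $q_0$. By Lemma 6.2 and (F1), the reduction of every leaf or limit leaf near $L_0$ meets $\Delta_0$ exactly once. For such a leaf, let the norm of $\eta\in\mathcal J$ be its length at this intersection point.

**Lemma 6.9.** *With this norm, $m$ is bounded for the leaves in a neighborhood of $L_0$.*

**Proof:** Otherwise there are leaves $L_k\to L_0$ with $m_k\to\infty$. Choose Jacobi forms $\eta_k$ of norm $m_k$ which have length one at points $q_k$ with $r(q_k)\ge r_1$. By Proposition 6.8, $\eta_k$ has length at least $r/C$ everywhere.

Write $\eta_k$ as in (6.4), in the parametrization centered at $q_k$. By Lemma 6.6(a), after passing to a subsequence, $|W_k|$ is bounded below on some circle around $0$. It is then bounded below inside that circle. Since $W_k(0)$ is bounded, Harnack's inequality for $\log|W_k|$ bounds $W_k$ on a smaller disc. So $\eta_k$ is bounded near some regular point of the limit curve.

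Along the regular part the convergence is smooth. The same Harnack inequality therefore propagates the bound over an irreducible component. The forms $\eta_k$ are $G$-invariant, since $G$ acts trivially on $H^1(C)$. By Lemma 6.2 they are bounded near $q_0$. This contradicts $m_k\to\infty$. $\Box$

**Proof of Proposition 6.1:** By Corollary 6.4 we need only consider a point $p\in\Sigma\cap\mathrm{int}\,N$. Let $\mathcal K$ be the set of limit leaves through $p$.

The limit leaf through a point of $\hat Y\setminus D$ depends continuously on that point, by Corollary 6.4 and compactness. The set $\mathcal K$ is the cluster set of this map at $p$. Since $D$ does not locally disconnect $\hat Y$, the set $\mathcal K$ is connected. Suppose that it contains $L_0$ and some other limit leaf.

Choose a smooth function $\kappa\ge0$ on $\Delta_0$, supported very near $q_0$, whose only maximum is at $q_0$. To a leaf or limit leaf assign the value of $\kappa$ at its intersection with $\Delta_0$, or zero if it misses the support. This assignment is continuous, so its values on $\mathcal K$ fill an interval.

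At level zero it defines a function $c$ on $\hat Y\setminus D$ near $p$, which is the limit of the corresponding functions at levels $a\neq0$. Proposition 6.8 and Lemma 6.9 give two bounds:

- $c$ is locally Lipschitz, with $|dc|_{\omega_0}\le C/r$;
- the derivatives of $c$ along the Hamiltonian fields of the $\zeta_i$ are $O(|\log r|)$.

Center $\zeta$ at $p$, and multiply $x,y,\zeta$ by constants so that $\omega$ is standard at $p$ and $\Omega_Y$ is a positive multiple of $dw\wedge d\zeta$ there. By the first bound, for some sequence $\varepsilon_j\to0$ the functions $c(\varepsilon_j^2w,\varepsilon_j\zeta)$ converge locally uniformly on $\{w\ne0\}$. By the second bound, the limit $c_\infty$ depends only on $w$.

Only countably many level sets of $c_\infty$ have interior points. Choose $L,L'\in\mathcal K$ with distinct values outside this countable set. Along a subsequence, $L$ and $L'$ have tangent cones at $p$. These are nonzero invariant special Lagrangian cones in $\mathbb C^3$.

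The function $c_\infty$ is constant on the reduction of each cone. So $w$ has rank at most one there. Its rank is exactly one at regular points, since $\mathrm{Re}\,\Omega_Y>0$. By scale invariance, $w$ locally ranges over a ray. By the Lagrangian condition $\zeta$ also has rank one, and $\mathrm{Im}(dw\wedge d\zeta)=0$ fixes its direction. Using scale invariance again, each reduced cone is a finite sum of half-planes
$$\{w\in e^{\sqrt{-1}\theta}\mathbb R_+,\ \ \zeta\in e^{-\sqrt{-1}\theta}\mathbb R\}.$$
The two cones have no half-plane in common, because $c_\infty$ takes different values on them.

By Lemma 6.3 and a diagonal argument, the two reduced cones are limits of rescaled reduced leaves $C_j$ and $C_j'$ lying in a common level. These curves are distinct, hence disjoint. They converge in the Hausdorff sense, and as currents off $D$.

The half-planes with angles $\theta$ and $\theta+\pi$ form a plane $\Pi_\theta$. No other half-plane comes near a nonzero point of their common edge. Since $C_j$ has no boundary, its degree over $\Pi_\theta$ is the same on both sides of the edge. So opposite half-planes have equal multiplicities.

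Thus the reduced cones are $\sum n_i\Pi_{\theta_i}$ and $\sum n'_k\Pi_{\theta'_k}$, with no plane in common. Distinct planes $\Pi_\theta$ meet only at the origin. They meet positively, since they are complex lines for one constant complex structure. So for large $j$ the intersection number of $C_j$ and $C_j'$ in the unit ball is $\sum n_in'_k>0$. This contradicts their disjointness. $\Box$

We take the leaves and the limit leaves as the fibers in the negative zone.

## 7. Special Lagrangian torus fibration structure

**Proof of Theorem 1.1:** Let $B$ be the set consisting of the generic tori and of the fibers through points of $E_2$ constructed in Sections 5 and 6. Each member of $B$ is a connected $G$-invariant special Lagrangian cycle of multiplicity one and period $(2\pi)^3$. It is either a generic torus or contained in $E_2$.

No member crosses a wall. A generic torus that meets $E_2$ is invariant under the symmetry of its zone. So it coincides with the fiber constructed there, by §5.1, Lemma 5.1(a) or Proposition 6.1. Hence every point of $X$ lies on exactly one member of $B$. This defines $\pi:X\to B$. We give $B$ the topology of convergence of currents.

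*Continuity.* By (F1) it suffices to show that a limit $L'$ of fibers is a fiber. This is clear for generic tori, for positive zones and for bands. For negative zones it follows from Lemma 5.1(b) and the definition of limit leaves.

Suppose that the fibers lie in one slab. Then $L'$ is invariant under the circle of that slab.

Suppose instead that they lie in slabs of index $n\to\infty$. Then $L'\subset H_\infty$, where $\omega=dd^c\varphi_\infty$. The wall $H_\infty$ is a level set of the moment map of $\nu$. So $\nu$ is tangent to the Lagrangian cycle $L'$ almost everywhere, and $L'$ is $\nu$-invariant.

In both cases we are in situation (S). The cycle $L'$ is connected, so by Lemma 5.1(a) it is supported in one fiber. It is $G$-invariant and has the same period as that fiber. By Lemma 3.3 they are equal. Thus $\pi$ is continuous, and $B$ is a compact connected metric space.

*The base.* Let $L\in B$. Take a small $3$-disc transverse to $L$ at a regular point. By (F1), every fiber near $L$ meets this disc exactly once, in a point which depends continuously on the fiber. So $\pi$ restricts to a homeomorphism from an open subset of the disc onto a neighborhood of $L$. Hence $B$ is a closed topological $3$-manifold.

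Since $X$ is simply connected, $\pi$ lifts to the universal cover of $B$. The lift is constant on the fibers, because they are connected. It therefore gives a section of the cover, so $B$ is simply connected. By Perelman's theorem that a closed simply connected $3$-manifold is a sphere [MT], $B$ is homeomorphic to $S^3$.

*The smooth fibers.* Let $B_0$ consist of the generic tori, the fibers of §5.1 without degenerate orbits, the lifts of good tori, and the limit leaves that miss $\Sigma$. The last are smooth tori by the proof of Lemma 5.1(b).

On these fibers nonzero Jacobi forms have no zeros. For generic tori this is Lemma 2.2. On any other of them, a Jacobi form is invariant under a circle without fixed points, and its contraction with the generator is constant. If this constant is nonzero, the form has no zeros. If it is zero, the form descends to the reduced torus, where it has no zeros.

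So the special Lagrangian deformations of such a fiber foliate a neighborhood of it. By (F1) and (F2) they are the nearby fibers. Hence $B_0$ is open and $\pi$ is a smooth torus bundle over it.

The remaining fibers cover a set of measure zero. In the zones of §5.1 they lie in finitely many level sets of $\lambda$. In the negative zones they lie in $\{\mu=0\}$. In the slabs we use Lemma 5.1(b) and Fubini's theorem. In particular $B_0$ is dense. Rescaling $\omega$ puts it in the hyperplane class. $\Box$

In the Fermat case the metric and every fiber are $G$-invariant. So we also obtain the fibration of the mirror anticipated in [R1, §7].

**Corollary 7.1.** *For $|\psi|$ large, the orbifold mirror quintic $X_\psi/\mathbb Z_5^3$ has an orbifold Kähler metric with a special Lagrangian torus fibration over $S^3$.* $\Box$

## 8. Comparison

Outside $E_1$ our fibers are small perturbations of the tori obtained by projecting $X$ to the coordinate hyperplanes. These are the tori used to compute the monodromy in [R1, §4]. Near a positive vertex the singularities are those of the Harvey–Lawson model, as expected in [R1, §5].

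In a negative zone the singular fibers lie in the hypersurface $\{\mu=0\}$ and meet the genus six curve $\{z_3=z_4=P=0\}$. This is the curve along which the Lagrangian fibration of [R1] is singular. Joyce [J1] predicts that its image in the base is in general a ribbon rather than a graph. Our proof allows both possibilities, and we have not classified these fibers.

The theorem gives the existence part of the SYZ proposal for the quintic, in the setting where the Kähler form may be chosen. It makes no claim about the Ricci-flat metric, nor about duality of the singular fibers.
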